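\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\pr}{\mathrm{pr}}

\title{Planar Surfaces of Section and\\ Finite Energy Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every cooriented contact structure on a closed three--manifold is shown to have a nondegenerate contact form whose Reeb flow admits an embedded global surface of section of genus zero, and whose symplectization carries a stable finite energy foliation. Apart from orbit cylinders, all leaves are spheres of index $2$ with simply covered elliptic ends. Such foliations were known for planar contact structures and for some further families. The obstructions to planarity are avoided by allowing negative punctures. The leaves are found as $\cH$--holomorphic maps, using von Bergmann's reduction to a scalar operator with a positive kernel element, and they are holomorphic because they have genus zero.
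\end{abstract}

\section{Introduction}

Let $Z$ be a closed connected oriented $3$--manifold and $F$ a positive cooriented contact structure on it. Given a contact form $\alpha$ for $F$, write $R$ for its Reeb field and $\pi_F$ for the projection onto $F$ along $R$. A $d\alpha$--compatible complex structure $J$ on $F$ extends to $\R\times Z$ by $J\partial_a=R$. A map $(a,v):(\dot S,j)\to\R\times Z$ from a punctured Riemann surface is holomorphic when
\begin{equation}\label{eq:CR}
 \pi_F\,dv\circ j=J\,\pi_F\,dv,\qquad v^*\alpha\circ j=da .
\end{equation}
Its energy is the supremum of $\int d(\chi(a)v^*\alpha)$ over nondecreasing $\chi:\R\to[0,1]$.

\begin{definition}[Stable Finite Energy Foliations]\label{def:fef}
A {\em finite energy foliation} for $(\alpha,J)$ is a smooth $\R$--invariant foliation of $\R\times Z$ by embedded holomorphic curves of uniformly bounded energy. We call it {\em stable} if the leaves have only finitely many asymptotic orbits, all nondegenerate, and
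\begin{enumerate}
\item[(a)] every leaf is Fredholm regular, and all nearby curves in its moduli space are leaves;
\item[(b)] every leaf other than an orbit cylinder has index $1$ or $2$, and the intersection number $C*C'$ of \cite{Sie} vanishes for any two such leaves.
\end{enumerate}
\end{definition}

Condition (a) is the notion of stability in \cite{W08}, and (b) is the one in \cite{FS}. We will verify both.

Hofer, Wysocki and Zehnder \cite{HWZ03} constructed stable foliations for generic data on the tight three--sphere, and Hofer proposed to study Reeb flows on all contact three--manifolds in this way; see \cite[\S1.3]{W08}. The first question in that program is which contact structures carry a stable foliation for {\em some} $(\alpha,J)$. Wendl \cite{W08} built Morse--Bott foliations for overtwisted structures. Structures supported by a planar open book are covered by \cite{ACH,Abb,W10b}. Foliations also exist on certain non--planar manifolds that are assembled from planar pieces \cite{W13,LVW}, and their existence survives contact connected sums \cite{FS}. The general case has, to our knowledge, remained open. The difficulty is that stable leaves have genus zero, whereas by Etnyre \cite{E04} some contact structures have no planar supporting open book.

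We settle the question. {\em Every $(Z,F)$ has a nondegenerate contact form with a global surface of section of genus zero} (Theorem \ref{thm:planar}), {\em and for a suitable $J$ this form has a stable finite energy foliation whose nontrivial leaves are all spheres of index $2$} (Theorem \ref{thm:main}). The form has to be chosen. Wendl \cite[\S1.3]{W08} reports that on some tight manifolds stable foliations do not exist for generic data; see Remark \ref{rem:sharp}. For comparison, the broken books of \cite{CDR} and the Birkhoff sections of \cite{CM,CDHR} exist for generic forms but come with no bound on the genus. The genus zero sections of \cite{HSW} and the open books studied in \cite{Ste} have positive boundary.

To deal with pages of higher genus, Abbas, Cieliebak and Hofer \cite{ACH} relaxed \eqref{eq:CR} as follows.

\begin{definition}
A map $v:(\dot S,j)\to Z$ is {\em $\cH$--holomorphic} if it satisfies the first equation in \eqref{eq:CR} and $v^*\alpha\circ j$ is closed, with zero period around each puncture.
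\end{definition}

Von Bergmann \cite{vB} and Abbas \cite{Abb} proved that every contact structure has an $\cH$--holomorphic open book. The idea we take from \cite{vB} is to deform such a map along the Reeb direction. The linearization is then a scalar second order operator whose adjoint obeys the maximum principle and whose kernel is spanned by a positive function, so solutions foliate and cannot cross. This argument does not depend on the signs of the punctures. On a punctured sphere, moreover, an $\cH$--holomorphic map lifts to a solution of \eqref{eq:CR}. We therefore look for planar pages with both signs at the boundary.

For $z\in\mathbb C$ write $z=\sqrt{u/\pi}\,e^{2\pi i\varphi}$, so that $du\wedge d\varphi$ is the standard area form.

\begin{definition}\label{def:signed}
A {\em signed open book} for $\alpha$ consists of a link $B$ of closed Reeb orbits and a fibration $\theta:Z\setminus B\to\R/\Z$ with connected fibers and $d\theta(R)>0$. Each component of $B$ is required to be the core of a solid torus with coordinates $\lambda\in\R/\Z$ and $z$, where $u\le u_0$, in which
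\begin{equation}\label{eq:model}
 \alpha=(T-ku)\,d\lambda+u\,d\varphi,\qquad \theta=e\varphi .
\end{equation}
Here $T>0$, the number $k$ is irrational with $0<|k|<1$, and $e=k/|k|$ is called the {\em sign} of the component.
\end{definition}

In \eqref{eq:model} we have $R=(\partial_\lambda+k\partial_\varphi)/T$. Thus $d\theta(R)$ is bounded away from zero, and the closure of each page is an embedded surface with boundary $B$ that meets every other orbit in both time directions. In other words it is a global surface of section. If the page is oriented by $d\alpha$, its boundary orientation agrees with $R$ exactly where $e=1$.

Recall that an open book {\em supports} $F$ if some contact form for $F$ is positive on the binding and has differential positive on the pages. We use the following part of the Giroux correspondence.

\begin{theorem}[\cite{Gir}, see also \cite{E06}]\label{thm:giroux}
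Every $F$ is supported by an open book, and by each positive stabilization of it. Two contact structures supported by the same open book are isotopic.
\end{theorem}

The proof has three parts. Sections \ref{sec:lin}--\ref{sec:global} give a self--contained version of the local and global theory of \cite{vB} for graphs over a closed surface. Section \ref{sec:planar} contains the main construction. A periodic Reeb flow over $S^2$ has sections of degree two and large genus, as well as sections of degree one and genus zero. We show that every contact manifold is obtained from such a flow by Dehn twists along annuli that lie in pages of both kinds. The first open book identifies the contact structure, and the second is the planar one. Section \ref{sec:fef} makes its pages holomorphic.

\section{The Linearized Equation}\label{sec:lin}

Until the end of Section \ref{sec:global} there are no punctures. Let $\Sigma$ be a closed connected surface with an area form $\omega$ of total area $V$, and let $\Phi$ be a diffeomorphism preserving $\omega$. Put
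\[
 D(x,t)=(\Phi^{-1}(x),t+1),\qquad N=(\Sigma\times\R)/D .
\]
The field $\partial_t$ takes the place of $R$. We fix a $D$--invariant one--form
\[
 \alpha=\rho\,dt+\beta_t,\qquad\rho>0,
\]
with no condition on $d\alpha$, and a smooth $D$--invariant family $j_t$ of complex structures on $\Sigma$ inducing the orientation of $\omega$. Projection along $\partial_t$ turns $j_t$ into a complex structure $J$ on $\ker\alpha$.

For $f:\Sigma\to\R$ let $v_f(x)=(x,f(x))$. A subscript $f$ on a $t$--dependent object means that it is evaluated at $t=f(x)$. The first equation in \eqref{eq:CR} holds for $v_f$ with $j=j_f$. Set $\cA_t\eta=\rho(\cdot,t)\,\eta\circ j_t$ for one--forms $\eta$, and $b_t=\beta_t\circ j_t$. Then $v_f$ is $\cH$--holomorphic if and only if
\begin{equation}\label{eq:scalar}
 \cF(f):=d(v_f^*\alpha\circ j_f)=d(\cA_f\,df+b_f)=0 .
\end{equation}
We call such an $f$ a {\em solution}, and $V^{-1}\int f\omega$ its {\em mean}. Since $D$ carries the graph of $f$ to that of $f\circ\Phi+1$, the latter function is a solution whenever $f$ is.

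The next lemma corresponds to \cite[Lemma 2.2]{vB}. It concerns operators from functions to two--forms of the type
\begin{equation}\label{eq:L}
 Lw=d(\rho\,dw\circ j+w\kappa),
\end{equation}
where the function $\rho>0$, the complex structure $j$ and the one--form $\kappa$ are smooth.

\begin{lemma}\label{lem:lin}
The linearization of $\cF$ at a smooth function $f$ is of type \eqref{eq:L}. For any two smooth functions $f,f'$ there is an operator $L$ of this type with $\cF(f)-\cF(f')=L(f-f')$.
\end{lemma}

\begin{proof}
In both cases use $\rho_f$ and $j_f$. For the linearization take $\kappa=(\partial_t\cA)_f\,df+(\partial_tb)_f$. For the difference let $w=f-f'$ and $f^s=f'+sw$. Then
\[
 \cA_fdf+b_f-\cA_{f'}df'-b_{f'}
 =\cA_fdw+w\int_0^1\big((\partial_t\cA)_{f^s}df'+(\partial_tb)_{f^s}\big)\,ds,
\]
and we let $\kappa$ be the integral.
\end{proof}

\section{Local Theory for Graphs}\label{sec:local}

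The following two statements are the analogues of Lemma 3.2 and Theorem 3.3 of \cite{vB}. Fix a H\"older exponent $0<\gamma<1$.

\begin{lemma}\label{lem:positive}
Let $L$ be of type \eqref{eq:L}, acting on $C^{2,\gamma}(\Sigma)$. Its image consists of the $C^{0,\gamma}$ two--forms of integral zero, and its kernel is spanned by a strictly positive function.
\end{lemma}

\begin{proof}
The operator is elliptic and formally self--adjoint up to lower order terms, so it has index $0$. Integration by parts gives $\int y\,Lw=\int w\,L^*y$ with
\[
 L^*y=d(\rho\,dy\circ j)-dy\wedge\kappa .
\]
There is no term of order zero, so by the strong maximum principle $\ker L^*$ consists of the constants. This identifies the image of $L$ and shows that $\ker L$ is spanned by a single function $w$.

Suppose that $w$ takes both signs. Then $\int hw\,\omega=0$ for some smooth $h>0$, and the Fredholm alternative provides $y$ with $L^*y=h\omega$. At a minimum of $y$, however, $L^*y=-\rho\,(\Delta y)\,\omega\le0$, where $\Delta=\mathrm{div}\,\mathrm{grad}$ for the metric $\omega(\cdot,j\cdot)$. This is a contradiction. So we may assume $w\ge0$, and Harnack's inequality gives $w>0$.
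\end{proof}

We will deform $\alpha$ through the forms
\[
 \alpha_\sigma=(1-\sigma)\,dt+\sigma\alpha,\qquad0\le\sigma\le1,
\]
keeping $j_t$ fixed. Write $\cF_\sigma$ for the corresponding operators \eqref{eq:scalar}.

\begin{theorem}\label{thm:local}
A solution for $\alpha_{\sigma_0}$ with mean $c_0$ belongs to a smooth family $f_{\sigma,c}$ of solutions for $\alpha_\sigma$ with mean $c$, defined for $(\sigma,c)$ near $(\sigma_0,c_0)$. Moreover $\partial_cf_{\sigma,c}>0$.
\end{theorem}

\begin{proof}
The map $f\mapsto(\cF_\sigma(f),V^{-1}\int f\omega)$ sends $C^{2,\gamma}(\Sigma)$ to pairs consisting of a two--form of integral zero and a real number. Its derivative at the given solution is invertible by Lemmas \ref{lem:lin} and \ref{lem:positive}. The implicit function theorem and elliptic regularity give the family. The function $\partial_cf_{\sigma,c}$ lies in the kernel of the linearization and has mean $1$, so it is positive.
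\end{proof}

\section{Global Theory and Compactness}\label{sec:global}

In this setting the no--first--intersection property \cite[Lemma 4.1]{vB} becomes a comparison principle.

\begin{lemma}\label{lem:disjoint}
The graphs of two distinct solutions for the same form are disjoint.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lin} their difference lies in the kernel of an operator of type \eqref{eq:L}. By Lemma \ref{lem:positive} it has no zeros.
\end{proof}

Compactness in \cite{vB} comes from using a known solution as a barrier. We have no solution to begin with, so we bound the height of a graph directly, by a level set argument in the style of \cite{Tal}.

\begin{lemma}\label{lem:height}
There is a constant $C$ such that $\max f-\min f\le C$ for every $\sigma\in[0,1]$ and every solution $f$ for $\alpha_\sigma$.
\end{lemma}

\begin{proof}
The metrics $\omega(\cdot,j_t\cdot)$ all have area form $\omega$, and those at $t$ and $t+1$ are isometric. Hence there is $c_0>0$ such that, in each of them, a smooth domain of area $m$ has perimeter at least $c_0\min(m,V-m)^{1/2}$. Write $\alpha_\sigma=\rho\,dt+\beta_t$. By $D$--invariance there is $C_0$, independent of $\sigma$, with $1/\rho\le C_0$ and $|\beta_t|\le C_0$ in the metric at time $t$.

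Give $\Sigma$ the metric $\omega(\cdot,j_f\cdot)$. Let $t\in(\min f,\max f)$ be a regular value, let $m(t)$ be the area of $\{f>t\}$, and let $\ell(t)$ be the length of $\{f=t\}$. Along this level set the metric equals $\omega(\cdot,j_t\cdot)$, so
\[
 \ell(t)\ge c_0\min(m(t),V-m(t))^{1/2}.
\]
Integrate \eqref{eq:scalar} over $\{f>t\}$. With $\nu=\nabla f/|\nabla f|$, Stokes' theorem gives
\[
 \int_{f=t}\big(\rho\,|df|+\beta_t(\nu)\big)\,d\ell=0,
 \qquad\text{hence}\qquad\int_{f=t}|df|\,d\ell\le C_0^2\,\ell(t).
\]
By the coarea formula and the Cauchy--Schwarz inequality,
\[
 -m'(t)=\int_{f=t}\frac{d\ell}{|df|}\ge\frac{\ell(t)}{C_0^2}
 \ge\frac{c_0}{C_0^2}\min(m(t),V-m(t))^{1/2}.
\]
Let $\Psi(m)=\int_0^m\min(y,V-y)^{-1/2}dy$. The function $\Psi(m(t))$ is nonincreasing with values in $[0,2\sqrt{2V}]$. By Sard's theorem its derivative is at most $-c_0/C_0^2$ almost everywhere on $(\min f,\max f)$. So $C=2\sqrt{2V}\,C_0^2/c_0$ will do.
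\end{proof}

\begin{theorem}\label{thm:global}
For each $c\in\R$ there is exactly one solution $f_c$ for $\alpha$ with mean $c$. The map $(x,c)\mapsto(x,f_c(x))$ is a diffeomorphism of $\Sigma\times\R$, and
\[
 \partial_cf_c>0,\qquad |f_c-c|\le C,\qquad f_{c+1}=f_c\circ\Phi+1 .
\]
\end{theorem}

\begin{proof}
Fix $c$ and consider the set of $\sigma$ for which $\alpha_\sigma$ has a solution with mean $c$. It contains $0$, since constants are solutions for $dt$. It is open by Theorem \ref{thm:local}.

By Lemma \ref{lem:height} all these solutions satisfy $|f-c|\le C$. Equation \eqref{eq:scalar} is therefore a uniformly elliptic equation in divergence form with uniformly bounded coefficients. The De Giorgi--Nash estimate \cite[Theorem 8.24]{GT} bounds $f$ in a H\"older norm, and with it the coefficients. The Schauder estimates \cite[Theorem 8.32 and Chapter 6]{GT} then bound all derivatives of $f$. So the set is closed, and it contains $1$.

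Uniqueness follows from Lemma \ref{lem:disjoint}, and it implies the formula for $f_{c+1}$. By Theorem \ref{thm:local}, $f_c$ is smooth in $c$ with $\partial_cf_c>0$. Together with $|f_c-c|\le C$ this gives the diffeomorphism.
\end{proof}

\section{Planar Surfaces of Section}\label{sec:planar}

Fix $g\ge3$ and points $p_1,\dots,p_{2g+2}$, in this order, on a great circle of $S^2$. Let $\hat P\to S^2$ be the double cover branched at these points, with involution $\iota$. We denote their preimages by the same letters and put $P^\circ=\hat P\setminus\{p_1,\dots,p_{2g+2}\}$. This is the interior of a compact surface $P$ with genus $g$ and $2g+2$ boundary components.

Call a simple closed curve in $P^\circ$ {\em univalent} if it maps injectively to $S^2$ and its image has branch points on both sides. The number on each side is then even. Let $\Mod(P)$ be the mapping class group relative to the boundary, and let $\tau_c$ be the Dehn twist about a curve $c$.

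We need three standard facts from \cite[Chapter 4]{FM}, for surfaces of genus $g\ge3$.
\begin{itemize}
\item The mapping class group of a compact surface is generated by twists about nonseparating curves, and these are conjugate to one another.
\item (Humphries) If there is one boundary component, it is generated by the twists about a chain $c_1,\dots,c_{2g}$ and about a boundary curve of a neighborhood of $c_1\cup c_2\cup c_3$. Either boundary curve may be used, since the hyperelliptic involution exchanges them.
\item (Birman) The kernel of the homomorphism that forgets a marked point consists of the maps pushing that point along loops. For a simple loop the push is $\tau_c\tau_{c'}^{-1}$, where $c$ and $c'$ bound an annular neighborhood of the loop.
\end{itemize}

\begin{lemma}\label{lem:generate}
The twists about univalent curves generate $\Mod(P)$.
\end{lemma}

\begin{proof}
Let $G$ be the subgroup they generate. For $1\le i\le2g+1$ let $\hat c_i\subset\hat P$ be the preimage of the arc from $p_i$ to $p_{i+1}$. These simple closed curves form a chain, in which $\hat c_i$ crosses $\hat c_{i+1}$ at $p_{i+1}$.

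A {\em push--off} of $\hat c_i$ is a graph over $\hat c_i$ in a thin tubular neighborhood that misses $p_i$ and $p_{i+1}$. Its isotopy class in $P^\circ$ is determined by the sides on which it passes these two points. If the sides agree, it is isotopic to a lift of a circle surrounding the arc, which is univalent. Otherwise we call it {\em mixed}.

\smallskip
{\em Step 1: $G$ contains $\tau_m$ for each mixed push--off $m$ of $\hat c_i$, $i\le2g$.}
Orient $\hat c_i$ so that $m$ lies to its left at $p_i$, and hence to its right at $p_{i+1}$. Choose oriented coordinates $(x,y)$ centered at $p_{i+1}$ in which $\iota=-\mathrm{id}$, the curve $\hat c_i$ is the positively directed $x$--axis, and $\hat c_{i+1}$ is the $y$--axis. Orient $\hat c_{i+1}$ upward and let $c$ be its left push--off. Near the origin, $m=\{y=-\delta\}$ and $c=\{x=-\delta\}$. These curves meet exactly once, so their oriented smoothing is $\tau_c^{\pm1}(m)$.

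Let $\hat d$ be the oriented smoothing of $\hat c_i\cup\hat c_{i+1}$, modeled near the origin on a hyperbola $xy=\mathrm{const}<0$. It can be taken $\iota$--invariant, and it contains the branch points $p_i$ and $p_{i+2}$ and no others. It is thus the preimage of an embedded arc from $p_i$ to $p_{i+2}$.

The origin lies between the two branches of the hyperbola. It also lies between the two branches of the smoothing of $m\cup c$, which run through the second and fourth quadrants at $(-\delta,-\delta)$. In addition, that smoothing lies to the left of $\hat d$ at both $p_i$ and $p_{i+2}$. Hence $\tau_c^{\pm1}(m)$ is isotopic in $P^\circ$ to the left push--off of $\hat d$, which is univalent. Since $\tau_c\in G$, we get $\tau_m\in G$.

\smallskip
{\em Step 2: a subsurface of genus $g$.}
Take three disjoint circles in $S^2$, closely surrounding the arcs $[p_1,p_2]$ and $[p_3,p_4]$ and, further out, the arc $[p_1,p_4]$. They bound a pair of pants over which the covering is trivial. Choose one sheet over it, and call its boundary curves $c_1$, $c_3$ and $b$, in the same order. For the other $i\le2g$ let $c_i$ be a univalent push--off of $\hat c_i$, with $c_2$ disjoint from $b$. Then $c_1,\dots,c_{2g}$ is a chain.

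The curve $c_2$ meets the chosen pair of pants in a single arc from $c_1$ to $c_3$. So $b$ is isotopic in $P^\circ$ to a boundary curve of a neighborhood of $c_1\cup c_2\cup c_3$. Let $K_0\subset P^\circ$ be a thin regular neighborhood of the whole chain. It has genus $g$ and one boundary component. By Humphries' theorem, $G$ contains the image of $\Mod(K_0)$.

\smallskip
{\em Step 3: adding the branch points.}
For $1\le j\le2g+1$ let $c_j'=c_{\min(j,2g)}$. Join $p_j$ to $c_j'$ by a short fiber of the tubular neighborhood in which $c_j'$ is a graph. The interior of this arc can be taken disjoint from the chain. Sliding $c_j'$ along it across $p_j$ produces a mixed push--off $m_j$.

Let $K_j$ be the union of $K_{j-1}$ and a thin neighborhood of this arc. Let $\Gamma_j$ be the mapping class group of $K_j$ fixing its boundary and each of $p_1,\dots,p_j$. The inclusion $K_{j-1}\subset K_j$ splits the homomorphism that forgets $p_j$. So $\Gamma_j$ is generated by $\Gamma_{j-1}$ and the pushes of $p_j$.

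As the genus is positive, it suffices to push along nonseparating simple loops. After an isotopy such a loop meets $K_{j-1}$ in one nonseparating arc with prescribed endpoints on the boundary. By the classification of surfaces, $\Gamma_{j-1}$ acts transitively on the isotopy classes of these arcs. All these pushes are therefore conjugate under $\Gamma_{j-1}$ to $(\tau_{m_j}\tau_{c_j'}^{-1})^{\pm1}$. Hence $\Gamma_j$ is generated by $\Gamma_{j-1}$ and $\tau_{m_j}$.

The complement of $K_{2g+1}$ in $\hat P$ is a disk containing only $p_{2g+2}$. So $\Gamma_{2g+1}$ is the quotient of $\Mod(P)$ by the central subgroup generated by the boundary twists at $p_1,\dots,p_{2g+1}$. By Steps 1 and 2 and induction on $j$, the group $G$ maps onto this quotient. It follows that $G$ is normal in $\Mod(P)$. It contains a nonseparating twist, so $G=\Mod(P)$.
\end{proof}

The next lemma supplies the planar pages. It is here that negative binding components arise.

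\begin{lemma}\label{lem:degree_one}
Let $\pr:Y\to S^2$ be a principal $\R/2\Z$--bundle with generator $\partial_t$. Let $A_1,\dots,A_n\subset Y$ be disjoint compact annuli, each embedded into $S^2$ by $\pr$, such that no point lies in three of the images. Then there are a finite set $Q$, disjoint from the images, and a smooth map $\theta:Y\setminus\pr^{-1}(Q)\to\R/\Z$ with the following properties.
\begin{enumerate}
\item[(a)] On each fiber, $\theta$ is an orientation preserving diffeomorphism.
\item[(b)] $\theta$ is constant on each $A_i$, and $\partial_t\theta=\frac12$ near $A_i$.
\item[(c)] Near the fiber over each $q\in Q$ we have $\theta=\lambda\pm\varphi'$. Here $(u,\varphi')$ are polar coordinates centered at $q$ and $\lambda\in\R/\Z$ is a fiber coordinate with $\partial_\lambda=2\partial_t$. These coordinates may be prescribed once $Q$ is known.
\end{enumerate}
\end{lemma}

\begin{proof}
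Enlarge the annuli slightly, preserving the hypotheses, and pick distinct $s_1,\dots,s_n\in\R/\Z$. We seek a positive function $\mu$ on $Y$ that equals $\frac12$ near the annuli and satisfies two conditions. First, $\int\mu\,dt=1$ over each fiber. Second, in a fiber meeting both $A_i$ and $A_j$, the integral of $\mu\,dt$ over the positive arc from $A_i$ to $A_j$ is the representative of $s_j-s_i$ in $(0,1)$. A fiber meets at most two annuli, so $\mu$ exists locally over $S^2$. The conditions are convex, so a partition of unity on $S^2$ gives a global $\mu$.

The maps from the fibers to $\R/\Z$ with derivative $\mu$ form a principal $\R/\Z$--bundle over $S^2$. By the choice of $\mu$, the conditions $\theta|_{A_i}=s_i$ are consistent and define a section of it over the union of the images. View this as a unit section of the associated complex line bundle. Keeping it fixed near the images of the original annuli, extend it to a global section with transverse zeros, and let $Q$ be the zero set. Normalizing gives $\theta$ with (a) and (b).

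Over a punctured disk around $q\in Q$, the map $\theta$ is homotopic to $\lambda\pm\varphi'$, the sign being determined by that of the zero. So $\theta-(\lambda\pm\varphi')$ lifts to a real function $h$. Replace $\theta$ by $\theta-\chi h$, where $\chi$ is a cutoff function on the base equal to $1$ near $q$. The new fiber derivative is a convex combination of positive ones. This achieves (c) and preserves (a) and (b).
\end{proof}

The construction below combines several familiar devices. Open books transverse to the fibers of a circle bundle appear in \cite{EO}, and the small parameter is that of Thurston and Winkelnkemper \cite{TW}. The regluing is a contact surgery of the kind used in \cite{FH}. Surgery presentations built from generators of the mapping class group were studied in \cite{Avd}. The new point is to make the surgery compatible with two open books at once.

\begin{theorem}\label{thm:planar}
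Every $(Z,F)$ has a nondegenerate contact form with a signed open book of genus zero. In particular, the Reeb flow of this form has an embedded global surface of section of genus zero.
\end{theorem}

\begin{proof}
A positive stabilization can be chosen to add a boundary component. If there are at least two, it can also be chosen to remove one and raise the genus by one. By Theorem \ref{thm:giroux}, $F$ is therefore supported by an open book with page $P$, for some $g\ge3$. Let $\psi\in\Mod(P)$ be its monodromy.

\smallskip
{\em Step 1: a periodic flow.}
Let
\[
 Y^\circ=(P^\circ\times\R)/\big((x,t+1)\sim(\iota x,t)\big),\qquad\Theta=t\bmod1 .
\]
Translation in $t$ makes $Y^\circ$ a principal $\R/2\Z$--bundle over the punctured sphere. Choose an area form $\omega_0$ on $S^2$ of total area $2g+2$, and polar coordinates around each $p_i$ with $\omega_0=du\wedge d\varphi'$. Over the punctured disk around $p_i$ the double cover is connected. Hence $Y^\circ$ has coordinates $(\lambda,u,\varphi')$ there with
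\[
 \partial_\lambda=2\partial_t,\qquad\Theta=2\lambda+\varphi' .
\]
Adding the circles $\{u=0\}$ gives a principal bundle $\pr:Y\to S^2$. In the coordinate $\varphi=\varphi'+2\lambda$ we have $\Theta=\varphi$. So $\Theta$ is an open book on $Y$ with page $P$. Call its monodromy $\psi_0$.

Because the total area equals the number of punctures, $\omega_0$ has a primitive $\beta$ on the punctured sphere with $\beta=(u-1)\,d\varphi'$ near each $p_i$. For a small $u_1$ and $0<\varepsilon<1$, let $\beta_\varepsilon=\varepsilon\beta$ outside the disks $\{u\le u_1\}$. Inside them let $\beta_\varepsilon=(U(u)-1)\,d\varphi'$, where $U'>0$, $U(u)=u$ near $0$, and $U(u)-1=\varepsilon(u-1)$ near $u_1$. Put
\[
 \alpha^\varepsilon=d\Theta+\pr^*\beta_\varepsilon .
\]
Near the added circles this form is $2\,d\lambda+u\,d\varphi'$. It is thus a smooth connection form with positive curvature, that is, a contact form with Reeb field $\partial_t$. The open book $\Theta$ supports its kernel.

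\smallskip
{\em Step 2: the twists.}
By Lemma \ref{lem:generate} we can write $\psi=\psi_0\tau_n\cdots\tau_1$, where each $\tau_i$ is a right or left twist about a univalent curve. Let $C_i\subset S^2$ be the image of that curve. If $C_i$ bounds a disk containing $2m$ branch points, then $\int_{C_i}\beta$ equals the area of the disk minus $2m$. There are branch points on both sides, so an isotopy in the punctured sphere can give this area any value in $(0,2g+2)$. We arrange that $\int_{C_i}\beta=0$. After small Hamiltonian perturbations, no three of the $C_i$ have a common point.

Choose $0<t_1<\dots<t_n<1$, and let $A_i$ be a thin annulus around the $i$--th curve in the page $P^\circ\times\{t_i\}$. These annuli satisfy the hypotheses of Lemma \ref{lem:degree_one}. Take $u_1$ so small that their images avoid the disks $\{u\le u_1\}$.

We may assume that $A_i$ has coordinates $(x,y)\in[-\delta,\delta]\times\R/\Z$ with $\omega_0=dx\wedge dy$ and $C_i=\{x=0\}$. Then $\beta=x\,dy+dE$ for some function $E$. Represent $\tau_i$ by $(x,y)\mapsto(x,y+\nu(x))$, where $\nu(-\delta)=0$ and $\nu'$ is even, supported in $(-\delta,\delta)$, and has integral $\pm1$. Then
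\[
 \tau_i^*\beta-\beta=dH_i,\qquad H_i=\int_{-\delta}^xs\,\nu'(s)\,ds+E\circ\tau_i-E .
\]
Since $s\nu'(s)$ is odd, $H_i$ vanishes near $\partial A_i$.

Cut $Y$ along each $A_i$, and glue the point $p$ on the lower side to $\tau_i(p)$ on the upper side. This gives a closed manifold $Z'$ with a smooth vector field $\partial_t$. Fix disjoint intervals $[t_i-\eta,t_i]\subset(0,1)$ and functions $\chi_i(t)$ equal to $0$ near $t_i-\eta$ and to $1$ near $t_i$. On the flow box $A_i\times[t_i-\eta,t_i]$ below the cut, replace $\alpha^\varepsilon$ by
\[
 dt+\varepsilon\beta+\varepsilon\,d(\chi_iH_i).
\]
Just below the cut this equals $dt+\varepsilon\tau_i^*\beta$. We therefore obtain a smooth form $\alpha'$ on $Z'$.

In the flow boxes, $d\alpha'=\varepsilon\omega_0$ and $\alpha'(\partial_t)=1+\varepsilon\chi_i'H_i$. Neither $\chi_i$ nor $H_i$ depends on $\varepsilon$. For small $\varepsilon$, then, $\alpha'$ is a contact form whose Reeb field is a positive multiple of $\partial_t$. The map $\Theta$ descends to an open book on $Z'$ with page $P$ and monodromy $\psi_0\tau_n\cdots\tau_1=\psi$, and this open book supports $\ker\alpha'$. By Theorem \ref{thm:giroux}, $(Z',\ker\alpha')$ is contactomorphic to $(Z,F)$.

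\smallskip
{\em Step 3: the planar open book.}
Take $Q$ and $\theta$ from Lemma \ref{lem:degree_one}, and let $B=\pr^{-1}(Q)$. A neighborhood of $B$ is untouched by Step 2. By (b), $\theta$ is a function of $t$ alone in a thin flow box around each $A_i$. It therefore descends to a smooth map on $Z'\setminus B$. By (a) and (c) this map is a fibration with $\partial_t\theta>0$.

A level set of $\theta$ that misses the annuli is the same in $Z'$ as in $Y$. By (a) it is mapped diffeomorphically onto $S^2\setminus Q$. Hence all pages are connected and have genus zero.

\smallskip
{\em Step 4: the binding.}
Near a component of $B$, the form $\alpha'$ is a connection form with positive curvature. By Darboux's theorem we can prescribe the coordinates in (c) so that $\alpha'=2\,d\lambda+u\,d\varphi'$ and $\theta=\lambda+e\varphi'$, with $e=\pm1$. In the coordinate $\varphi=\varphi'+e\lambda$,
\[
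 \alpha'=(2-eu)\,d\lambda+u\,d\varphi,\qquad\theta=e\varphi .
\]
A form $\Lambda(u)\,d\lambda+u\,d\varphi$ is a positive contact form if $\Lambda-u\Lambda'>0$, and its Reeb field is then a positive multiple of $\partial_\lambda-\Lambda'\partial_\varphi$. Replace $2-eu$ by a $C^1$--close function $\Lambda$ that differs from it only for small $u$ and equals $T-ku$ near $0$. Here $k$ is irrational and close to $e$, with $|k|<1$. Then $e\Lambda'<0$, so the pages remain transverse to the Reeb field. The linear interpolation consists of contact forms, so by Gray's theorem the contact structure changes only by an isotopy. We now have a signed open book.

The solid tori in \eqref{eq:model} are invariant. As $k$ is irrational, their only closed orbits are the iterates of the cores, and these are nondegenerate. The remaining closed orbits of bounded period form a compact set disjoint from the solid tori. The usual genericity argument (see \cite[\S6]{HWZ98}) is local near these orbits. It makes the form nondegenerate after multiplication by a function that is $C^\infty$--close to $1$ and equal to $1$ on the solid tori. The condition $d\theta(R)>0$ persists.
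\end{proof}

\section{Finite Energy Foliations}\label{sec:fef}

The holomorphic open books of \cite{W10b,vB} are obtained by perturbing a stable Hamiltonian structure adapted to a positive binding. For signed open books we instead close up the pages and apply Theorem \ref{thm:global}.

Let $(B,\theta)$ be a signed open book for $\alpha$. We regard complex structures on $F$ as complex structures on $TZ/\R R$. Choose a compatible $J_0$ which, in the solid tori \eqref{eq:model}, is the standard structure of the $z$--disks $\{\lambda=\mathrm{const}\}$. In each solid torus put
\[
 a_0(u)=-\frac{T}{4\pi k}\log u+\frac{u}{4\pi}.
\]

\begin{lemma}\label{lem:close}
$Z\setminus B$ is the complement of finitely many closed orbits of $\partial_t$ in a mapping torus $N$ as in Section \ref{sec:lin}. Here $\Sigma$ is the page with its punctures filled in, $t\bmod 1=\theta$, and $\partial_t=R/d\theta(R)$. Moreover:
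\begin{enumerate}
\item[(a)] $J_0$ extends over $N$. Each puncture has a disk neighborhood with a coordinate $\zeta$, $|\zeta|=u^{1/2|k|}$, on which $\Phi$ is a rotation and $j_t=i$ for all $t$. Over this disk $\alpha=\frac{T}{|k|}dt+\beta$, where $\beta$ is independent of $t$ and $\beta\circ i=da_0$.
\item[(b)] There are a one--form $\bar\alpha$ on $N$ with $\bar\alpha(\partial_t)>0$ and a function $a_1$ on $Z\setminus B$ such that $(\alpha-\bar\alpha)\circ j=da_1$ on every surface transverse to $R$. Near $B$, the function $a_1-a_0$ is locally constant.
\end{enumerate}
\end{lemma}

\begin{proof}
On a solid torus minus its core, use the coordinates $\theta$ and
\[
 \zeta=u^{1/2|k|}e^{-2\pi ie\lambda}.
\]
Define $N$ by adding the circles $\{\zeta=0\}$. The field $R/d\theta(R)=\partial_\theta+\partial_\lambda/|k|$ rotates $\zeta$ at constant speed, so it extends smoothly.

The form $\eta=(d\varphi-k\,d\lambda)/|k|$ is closed and vanishes on $R$. A $(1,0)$--form for $J_0$ is
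\[
 \frac1{|k|}\big(d\log z-2\pi ik\,d\lambda\big)
 =\frac{du}{2|k|u}+2\pi i\,\eta
 =d\log\zeta+\frac{2\pi i}{k}\,d\theta .
\]
So $J_0$ is the standard structure of the $\zeta$--disks. In particular it extends over $N$ and is invariant under the flow near the added circles. The same formula shows that $\eta\circ j=du/(4\pi|k|u)$ on transverse surfaces.

In the solid torus, $d\alpha=|k|\,du\wedge\eta$. Replace it by $|k|\,dU(u)\wedge\eta$, where $U'>0$, $U=|\zeta|^2$ near $0$, and $U=u$ near $u_0$. This gives a smooth nowhere vanishing closed two--form on $N$ whose kernel is spanned by $R/d\theta(R)$. The flow of this field identifies the infinite cyclic cover of $N$ with $\Sigma\times\R$. The two--form is then the pullback of an area form $\omega$ on $\Sigma$, which is preserved by the return map $\Phi$.

Finally,
\[
 \alpha=\frac{T}{|k|}\,d\theta+\beta,\qquad
 \beta=-e(T-ku)\,\eta,\qquad
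 \beta\circ j=-\frac{T-ku}{4\pi ku}\,du=da_0 .
\]
This proves (a). For (b), choose a function $\chi(u)$ equal to $1$ near $0$ and to $0$ near $u_0$. Put $\bar\alpha=\alpha-\chi\beta$ and $a_1=-\int_u^{u_0}\chi\,da_0$ in the solid tori, and $\bar\alpha=\alpha$ and $a_1=0$ elsewhere.
\end{proof}

To check stability we quote two results. Let $C$ be an embedded finite energy curve of genus $g$ with nondegenerate asymptotic orbits, of which $n_0$ have even Conley--Zehnder index. Define $c_N$ by
\[
 2c_N=\ind(C)-2+2g+n_0 .
\]
\begin{itemize}
\item If $\ind(C)>c_N$, then $C$ is Fredholm regular, and its moduli space is locally a manifold of dimension $\ind(C)$ \cite[Theorem 1]{W10a}.
\item The product $*$ is homotopy invariant. By the adjunction formula, $C*C\ge c_N$, with equality if the asymptotic orbits are distinct and simply covered \cite{Sie}.
\end{itemize}

\begin{theorem}\label{thm:holomorphic}
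Suppose that $\alpha$ has a signed open book $(B,\theta)$ of genus zero. Then there is a compatible $J$ such that $(\alpha,J)$ has a stable finite energy foliation. Its leaves are the orbit cylinders over $B$ and a family of embedded spheres of index $2$, parametrized by $\R\times S^1$. Each sphere has one puncture for each component of $B$, with the sign of that component, and projects to the interior of a global surface of section.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:global} to $\bar\alpha$ and $J_0$ on $N$, and write $v_c=v_{f_c}$. The form $v_c^*\bar\alpha\circ j_{f_c}$ is closed. Since $\Sigma$ is a sphere, it equals $d\bar a_c$ for a unique function $\bar a_c$ of mean zero. Let $\dot\Sigma$ be the punctured sphere, and put $a_c=\bar a_c+a_1\circ v_c$ on it. By Lemma \ref{lem:close}(b), $(a_c,v_c)$ solves \eqref{eq:CR} for $\alpha$ and $J_0$. Near a puncture $a_c=a_0+h_c$, where $h_c$ is smooth on the whole $\zeta$--disk.

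We now straighten the ends, so that the foliation will be smooth across $\R\times B$. Let $\chi_\delta(\zeta)=\chi(|\zeta|/\delta)$, where $\chi$ takes values in $[0,1]$, vanishes near $[0,1]$, and equals $1$ near $[2,\infty)$. Near each puncture replace $f_c$ and $h_c$ by
\[
 f_c(0)+\chi_\delta\,(f_c-f_c(0))\qquad\text{and}\qquad h_c(0)+\chi_\delta\,(h_c-h_c(0)),
\]
and keep the old notation. The inequality $\partial_cf_c>0$ persists by convexity. The relation $f_{c+1}=f_c\circ\Phi+1$ persists because $\Phi$ is a rotation. So the maps $v_c$, $c\in\R/\Z$, still parametrize the fibers of a fibration of $Z\setminus B$ transverse to $R$.

On the annulus $\delta\le|\zeta|\le2\delta$ we have
\[
 v_c^*\alpha=\beta+O(1),\qquad da_c=da_0+O(1),
\]
uniformly in $c$ and $\delta$. The forms $\beta$ and $da_0=\beta\circ i$ are orthogonal and of equal norm, and this norm is of order $1/\delta$. For small $\delta$ it follows that $da_c\wedge v_c^*\alpha>0$ on the annulus. So there is a unique complex structure $j^c$ on it with $v_c^*\alpha\circ j^c=da_c$. It is positively oriented and equals $i$ near the boundary of the annulus. Extend it by $j_{f_c}$ elsewhere.

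Transport $j^c$ to $F$ by $\pi_F\,dv_c$. This defines a smooth compatible $J$, equal to $J_0$ near $B$, for which all the maps $(a_c+r,v_c)$, $r\in\R$, are holomorphic. Their images foliate $\R\times(Z\setminus B)$ smoothly.

Near a component of $B$ these curves are given by $\varphi=\mathrm{const}$ and $a=a_0(u)+\mathrm{const}$. Together with the orbit cylinder, they are the level sets of
\[
 (a,\lambda,z)\longmapsto z\exp\Big(\frac{2\pi k}{T}\big(a-\tfrac14|z|^2\big)\Big),
\]
which is a submersion for small $|z|$. We have thus obtained a smooth $\R$--invariant foliation of $\R\times Z$. The closure of each $v_c(\dot\Sigma)$ is an embedded global surface of section with boundary $B$.

Put $s=-(\log u)/4\pi k$. Then $s+i\lambda$ is a holomorphic coordinate on the end, and in it
\[
 z=z_0e^{-2\pi ks},\qquad a=Ts+O(1),\qquad es\to+\infty .
\]
So the puncture has sign $e$ and is asymptotic to the simply covered core. By Stokes' theorem the energy of every leaf is at most the total period of $B$.

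Trivialize $F$ along $B$ by the coordinate $z$. The linearized flow of the core rotates by $2\pi k$, so its Conley--Zehnder index is $\mu=2\lfloor k\rfloor+1=e$. The isomorphism $\pi_F\,dv_c:T\dot\Sigma\to v_c^*F$ sends $\partial_s$ to a section of winding number zero. The relative Chern number of $v_c^*F$ is therefore $\chi(\dot\Sigma)$. The standard index formula (see \cite{W10a}) gives
\[
 \ind=-\chi(\dot\Sigma)+2\chi(\dot\Sigma)+\sum_{\text{punctures}}e\mu
 =\chi(\dot\Sigma)+\#\{\text{punctures}\}=2 .
\]
All asymptotic orbits are odd, so $c_N=0$. Hence $C*C=0$ for each sphere $C$, and by homotopy invariance $C*C'=0$ for any two of them. This is condition (b) of Definition \ref{def:fef}.

The spheres are also regular, so their moduli space is locally a surface. Our two--parameter family injects continuously into it, and is open by invariance of domain. The orbit cylinders have index $0$ and $c_N=-1$, so they are regular and isolated. This is condition (a).
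\end{proof}

Theorems \ref{thm:planar} and \ref{thm:holomorphic} together give the main result.

\begin{theorem}\label{thm:main}
Let $F$ be a positive cooriented contact structure on a closed connected oriented $3$--manifold. There are a nondegenerate contact form $\alpha$ with $\ker\alpha=F$ and a compatible $J$ that admit a stable finite energy foliation. Every leaf is an orbit cylinder or an embedded sphere of index $2$ whose asymptotic orbits are distinct, simply covered and elliptic. The spheres project to the pages of a planar open book, and these pages are global surfaces of section. \qed
\end{theorem}

\begin{remark}\label{rem:sharp}
The negative punctures cannot be dispensed with. If all signs were positive, the planar open book would support $F$, and this is impossible for the examples of \cite{E04}.

Nor can $\alpha$ be taken to be an arbitrary generic form. Leaves of index $1$ are isolated up to translation, so a stable foliation has a leaf $C$ of index $2$. From $0=C*C\ge c_N$ we see that all asymptotic orbits of $C$ are odd. But the geodesic flow of a closed oriented hyperbolic surface has only even orbits, and so does every nearby Reeb flow. Theorem \ref{thm:main} shows that this obstruction belongs to the contact form and not to the contact structure.
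\end{remark}

\begin{thebibliography}{99}

\bibitem{Abb} C. Abbas, \emph{Holomorphic open book decompositions}, Duke Math. J. 158 (2011), 29--82.

\bibitem{ACH} C. Abbas, K. Cieliebak and H. Hofer, \emph{The Weinstein conjecture for planar contact structures in dimension three}, Comment. Math. Helv. 80 (2005), 771--793.

\bibitem{Avd} R. Avdek, \emph{Contact surgery and supporting open books}, Algebr. Geom. Topol. 13 (2013).

\bibitem{vB} J. von Bergmann, \emph{Embedded $\cH$--holomorphic maps and open book decompositions}, arXiv preprint, July 2009.

\bibitem{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz and A. Rechtman, \emph{Generic properties of 3--dimensional Reeb flows: Birkhoff sections and entropy}, Comment. Math. Helv. 99 (2024).

\bibitem{CDR} V. Colin, P. Dehornoy and A. Rechtman, \emph{On the existence of supporting broken book decompositions for contact forms in dimension 3}, Invent. Math. 231 (2023).

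\bibitem{CM} G. Contreras and M. Mazzucchelli, \emph{Existence of Birkhoff sections for Kupka--Smale Reeb flows of closed contact 3--manifolds}, Geom. Funct. Anal. 32 (2022).

\bibitem{E04} J. Etnyre, \emph{Planar open book decompositions and contact structures}, Int. Math. Res. Not. 2004, 4255--4267.

\bibitem{E06} J. Etnyre, \emph{Lectures on open book decompositions and contact structures}, Clay Math. Proc. 5 (2006), 103--141.

\bibitem{EO} J. Etnyre and B. Ozbagci, \emph{Open books and plumbings}, Int. Math. Res. Not. 2006.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FS} J. Fish and R. Siefring, \emph{Connected sums and finite energy foliations I: Contact connected sums}, J. Symplectic Geom. 16 (2018); arXiv:1311.4221.

\bibitem{FH} P. Foulon and B. Hasselblatt, \emph{Contact Anosov flows on hyperbolic 3--manifolds}, Geom. Topol. 17 (2013), 1225--1252.

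\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, second edition, Springer, 1983.

\bibitem{Gir} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem{HWZ98} H. Hofer, K. Wysocki and E. Zehnder, \emph{The dynamics on three--dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998), 197--289.

\bibitem{HWZ03} H. Hofer, K. Wysocki and E. Zehnder, \emph{Finite energy foliations of tight three--spheres and Hamiltonian dynamics}, Ann. of Math. 157 (2003), 125--255.

\bibitem{HSW} U. Hryniewicz, P. Salom\~ao and K. Wysocki, \emph{Genus zero global surfaces of section for Reeb flows and a result of Birkhoff}, J. Eur. Math. Soc. 25 (2023); arXiv:1912.01078.

\bibitem{LVW} S. Lisi, J. Van Horn--Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions II: Holomorphic curves and classification}, arXiv preprint, 2020.

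\bibitem{Sie} R. Siefring, \emph{Intersection theory of punctured pseudoholomorphic curves}, Geom. Topol. 15 (2011), 2351--2457.

\bibitem{Ste} E. Stenhede, \emph{From the bundle of cooriented lines to unexpected genus--one open books on Seifert fibered contact manifolds}, arXiv:2612.11957.

\bibitem{Tal} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa 3 (1976), 697--718.

\bibitem{TW} W. Thurston and H. Winkelnkemper, \emph{On the existence of contact forms}, Proc. Amer. Math. Soc. 52 (1975), 345--347.

\bibitem{W08} C. Wendl, \emph{Finite energy foliations on overtwisted contact manifolds}, Geom. Topol. 12 (2008), 531--616; arXiv:math/0611516.

\bibitem{W10a} C. Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010), 347--407.

\bibitem{W10b} C. Wendl, \emph{Open book decompositions and stable Hamiltonian structures}, Expo. Math. 28 (2010), 187--199.

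\bibitem{W13} C. Wendl, \emph{A hierarchy of local symplectic filling obstructions for contact 3--manifolds}, Duke Math. J. 162 (2013), 2197--2283.

\end{thebibliography}

\end{document}
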